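# Glauber dynamics for Ising models on sparse random graphs: the exact threshold for metastability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the ferromagnetic Ising model with inverse temperature $\beta$ and external field $B$ on the Erdős–Rényi graph, and on the configuration model with any limiting degree distribution of finite mean. We show that the limiting Galton–Watson tree has a critical field $B_c^{GW}(\beta)$ for uniqueness of the Gibbs measure, and that the quenched mixing time is exponential in the graph size $n$ if and only if $|B|<B_c^{GW}(\beta)$. For $|B|>B_c^{GW}(\beta)$, it is polynomial when the degrees have an exponential moment, and at most $n^{1+o(1)}$ for Erdős–Rényi graphs and for bounded degrees. The same dichotomy holds for the random field Ising model at all non-critical parameters.

The main tool is a deterministic locality theorem. For locally tree-like graphs whose small subsets are sparse, and for site-dependent fields of arbitrary signs, mixing is exponentially slow exactly when the phase coexistence on the limiting tree survives small opposing fields.

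## 1. Introduction

The Ising model on a sparse random graph is a standard model for cooperative behavior on a network. Its equilibrium theory in a uniform field is governed by the plus state on the local limit of the graph, which is a Galton–Watson tree [DM1, DGH]. The dynamics sees more than this. In a positive field the minus phase has negligible weight, yet Glauber dynamics started from the all-minus configuration can be trapped in it for an exponentially long time. The basic question is for which temperatures and fields this happens.

Can, van der Hofstad and Kumagai [CHK] studied this question on random regular graphs. They located the annealed transition at the uniqueness threshold of the regular tree, and gave bounds for the quenched one. They left open the exact quenched threshold. They also left open the case of general degrees, where even the critical field of the tree had not been studied. We solve both problems. Our contributions are as follows:

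- **(a)** For every degree distribution with finite mean, including scale-free ones, there is a critical field for uniqueness on the Galton–Watson tree. It is the exact threshold for exponentially slow mixing on the graph.
- **(b)** Above this field, mixing on the Erdős–Rényi graph takes almost linear time. The dichotomy extends to i.i.d. random fields of either sign.
- **(c)** Among locally tree-like graphs whose small subsets are sparse, exponentially slow mixing is a *local* property. We characterize it exactly, with no moment computation for the partition function.

We define the graphs in Section 1.1 and the spin systems in Section 1.2. Section 1.3 reviews earlier work, Section 1.4 contains the results, and Section 1.5 discusses them.

### 1.1. Random graphs with general degrees

Given degrees $(d_v)_{v\in[n]}$ with even sum $\ell_n$, the *configuration model* pairs the $\ell_n$ half-edges uniformly at random. Let $D_n$ be the degree of a uniform vertex. We always assume (D1) below, and sometimes (D2):

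- **(D1)** $D_n\to D$ in distribution, and $\mathbb E D_n\to\mathbb E D\in(0,\infty)$.
- **(D2)** $\sup_n\mathbb E e^{a_0D_n}<\infty$ for some $a_0>0$.

We write whp for "with probability $1-o(1)$". When $\mathbb E D_n^2=O(1)$, statements that hold whp transfer to the uniform simple graph with the same degrees [J]. The Erdős–Rényi graph $G(n,\lambda/n)$ is uniform given its degrees, and these satisfy (D1) and (D2) in probability, with $D$ Poisson. It is therefore included in all our results.

Define $K$ by $\mathbb P(K=k)=(k+1)\mathbb P(D=k+1)/\mathbb E D$, and put $\nu=\mathbb E K\in[0,\infty]$. Let $\mathsf T$ be the Galton–Watson tree with offspring law $K$. The configuration model converges locally in probability to the tree $(T,o)$ whose root has $D$ children, each the root of an independent copy of $\mathsf T$ [H, Chapter 4].

### 1.2. Ising model and Glauber dynamics

**1.2.1. Finite graphs.** Fix $\beta>0$ and write $\theta=\tanh\beta$. On a multigraph with $n$ vertices and real fields $(b_v)$, the Ising measure is
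$$\pi(\sigma)\propto\exp\Big(\beta\sum_{vw\in E}\sigma_v\sigma_w+\sum_v b_v\sigma_v\Big),\qquad\sigma\in\{-1,1\}^n .$$
One step of Glauber dynamics resamples the spin at a uniform vertex from its conditional law under $\pi$. We write $P$ for the transition matrix. The mixing time $t_{\rm mix}$ is the first time at which the total variation distance to $\pi$ is at most $1/4$ from every initial state.

**1.2.2. Trees.** A locally finite tree with fields has a smallest Gibbs measure $\mu^-$ and a largest one $\mu^+$ in the stochastic order $\preceq$. Give $T$ and $\mathsf T$ the fields $b_v=B+g_v$, where the $g_v$ are i.i.d., integrable and independent of the tree. Let $\mathsf T_v$ be the subtree below $v$, together with its fields. A *solution* is a measurable function $u(\mathsf T)\in[-\beta,\beta]$ such that the messages $u_v=u(\mathsf T_v)$ satisfy
$$u_v=\xi(h_v),\qquad h_v=b_v+\sum_{x\text{ child of }v}u_x,\qquad\xi(h)=\operatorname{atanh}(\theta\tanh h).\tag{1.1}$$
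There are a smallest solution $u^-$ and a largest solution $u^+$. The root magnetizations on $T$ are
$$m^\pm:=\mu^\pm(\sigma_o)=\tanh\Big(b_o+\sum_{x\sim o}u^\pm_x\Big).$$
We say that *uniqueness* holds if $\mu^+=\mu^-$ a.s., or equivalently if $u^+=u^-$ a.s.

The susceptibility of a solution is
$$\chi(u)=\mathbb E\sum_{x\in\mathsf T}\ \prod_{v\prec x}\xi'(h_v),$$
where $v\prec x$ runs over the strict ancestors of $x$. We call $u$ *stable* if $\chi(u)<\infty$ and, in the case $\nu=\infty$, also $\mathbb E u\ne0$.

### 1.3. Previous results about mixing on random graphs

Mossel and Sly [MS] proved that $t_{\rm mix}\le n^{1+O(1/\log\log n)}$ on $G(n,\lambda/n)$ when $\lambda\theta<1$, for arbitrary fields. In zero field this is sharp, because mixing is exponentially slow when $\lambda\theta>1$ [GM, DM2]. Metastability for general degrees was studied in [DHJN], in the limit $\beta\to\infty$ at fixed $n$.

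On random regular graphs, [CHK] prove $O(n\log n)$ mixing above the critical field $B_c^G$ of the regular tree. They also prove slow mixing along a subsequence below a field $B_c\le B_c^G$. Kuchukova, Pappik, Perkins and Yap [KPPY] used random regular graphs to produce slowly mixing examples in the non-uniqueness region. Gheissari, Perkins and Yap [GPY] computed the fixed-magnetization free energy of these graphs up to the reconstruction threshold.

These arguments for regular graphs compare the partition function with its mean. For general degrees the two typically differ by an exponential factor. Recent work on mixing within a phase [LS, PS] treats regular graphs, and [Han] treats random fields on graphs of bounded degree. We know of no earlier exact threshold in a non-zero field for a random graph with non-constant degrees.

### 1.4. Main results

**1.4.1. Uniform fields.** First take $g\equiv0$.

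**Proposition 1.1** (Critical field of the Galton–Watson tree). *There is $B_c^{GW}=B_c^{GW}(\beta)\in[0,\infty)$ such that uniqueness holds for $|B|>B_c^{GW}$ and fails for $|B|<B_c^{GW}$. Moreover, $B_c^{GW}>0$ if and only if $\nu\theta>1$.*

**Theorem 1.2** (Exact threshold for metastability). *Assume (D1), and let $b_v\equiv B$.*

*(i) If $|B|<B_c^{GW}$, there are $c,C>0$ such that $e^{cn}\le t_{\rm mix}\le e^{Cn}$ whp.*

*(ii) If $|B|\ge B_c^{GW}$, then $n^{-1}\log t_{\rm mix}\to0$ in probability.*

*(iii) If $|B|>B_c^{GW}$ and (D2) holds, there is $C$ such that whp*
$$t_{\rm mix}\le\begin{cases}n^C&\text{in general},\\ n^{1+C/\log\log n}&\text{for }G(n,\lambda/n),\\ n(\log n)^C&\text{for bounded degrees}.\end{cases}\tag{1.2}$$

For regular graphs $B_c^{GW}=B_c^G$. Thus Theorem 1.2 closes the quenched gap in [CHK] and removes the subsequence.

**1.4.2. Random fields.** Now give the graph the fields $b_v=B+g_v$, with $(g_v)$ i.i.d., integrable and independent of the graph.

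**Theorem 1.3** (Random field Ising model). *Assume (D1). For every $\beta$, both $u^-$ and $u^+$ are stable for Lebesgue-almost every $B$. Whenever both are stable, the following hold.*

*(i) If uniqueness fails, there are $c,C>0$ such that $e^{cn}\le t_{\rm mix}\le e^{Cn}$ whp.*

*(ii) If uniqueness holds, then $n^{-1}\log t_{\rm mix}\to0$ in probability. If in addition (D2) holds and $|g_v|$ has an exponential moment, then (1.2) holds whp.*

**1.4.3. Locality.** Let $G_n$ now be any deterministic sequence of multigraphs on $n$ vertices, with fields $(b_v)$. Consider three assumptions:

- **(A1)** The graphs, marked by their fields, converge in the local weak sense to a random rooted marked tree $(T,o,b)$.
- **(A2)** The variables $d_v+|b_v|$, for $v$ uniform in $G_n$, are uniformly integrable.
- **(A3)** For every $\gamma>0$ there is $\alpha(\gamma)>0$ such that, for large $n$, every set $S$ of at most $\alpha(\gamma)n$ vertices spans at most $|S|+\gamma\sum_{v\in S}d_v$ edges.

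Let $\mu^-_\varepsilon$ be the smallest Gibbs measure on $T$ for the fields $b_v+\varepsilon d_v$. Let $\mu^+_{-\varepsilon}$ be the largest one for the fields $b_v-\varepsilon d_v$. We say that *robust coexistence* holds if, for some $\varepsilon>0$,
$$\mathbb P\big(\mu^+_{-\varepsilon}\not\preceq\mu^-_\varepsilon\big)>0 .$$

**Theorem 1.4** (Locality of metastability). *Assume (A1) and (A2).*

*(i) If robust coexistence and (A3) hold, then $\liminf_n n^{-1}\log t_{\rm mix}>0$.*

*(ii) If robust coexistence fails, then $n^{-1}\log t_{\rm mix}\to0$.*

### 1.5. Discussion

**The mechanism behind slow mixing.** The messages of $\mu^-_\varepsilon$ form a strict supersolution of the tree recursion. An excess over this supersolution dies out along a single path within a bounded distance. It can therefore persist only on a subgraph that branches frequently, and (A3) forbids small subgraphs of this kind. We convert this deterministic fact into a bottleneck using the FKG inequality and a small exponential tilt.

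**Origins of the ideas.** Using the sparsity of small sets to finish off an iterative process is familiar from cores of random graphs [Łu] and from message-passing decoders [BM]. The extra field plays the role of sprinkling in percolation. The concavity argument in Lemma 3.3 is related to the uniqueness proof in [DM1]. Coexistence in a non-zero field on random subgraphs of nonamenable graphs was studied in [HSS]. Our rapid mixing proof uses the scheme of [MS], with their worst-case spatial mixing estimate replaced by one that holds throughout the stable uniqueness regime.

**The role of (A3).** Some assumption beyond local convergence is needed in Theorem 1.4(i). A disjoint union of $\sqrt n$ random regular graphs of size $\sqrt n$ converges locally to the regular tree. By Lemma 2.1(iii) below, it always mixes in time $e^{O(\sqrt n)}$.

**What we do not determine.** We do not identify the exponential rate in Theorem 1.2(i), or the order of the mixing time at $|B|=B_c^{GW}$. We do not claim that the bounds in (1.2) are optimal.

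**Organisation of the proof.** Section 2 collects preliminaries. Section 3 analyses the tree recursion and proves Proposition 1.1. Sections 4 and 5 prove the two parts of Theorem 1.4. Section 6 proves rapid mixing, and Section 7 deduces Theorems 1.2 and 1.3.

## 2. Preliminaries: Mixing times and small sets

### 2.1. Monotonicity, bottlenecks and spectral gaps

We use the FKG inequality, and the fact that Ising measures increase stochastically with the fields and the boundary condition. Glauber chains driven by the same vertices and the same uniform variables stay ordered if their initial states and their fields are ordered. We write $X^\pm$ for the chains started from $\pm\mathbf 1$. In *continuous time*, each vertex is updated at rate one. The censoring inequality [PW, Theorem 1.1] states that deleting updates from a given update sequence makes $X^+$ stochastically larger and $X^-$ stochastically smaller.

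Write $\Lambda(v,r)$ for the ball of radius $r$ around $v$. For a set $\mathcal A$ of configurations, put $\pi_{\mathcal A}=\pi(\cdot\mid\mathcal A)$ and $Q(\mathcal A,\mathcal A^c)=\sum_{\sig\in\mathcal A}\pi(\sig)P(\sig,\mathcal A^c)$, where $\sig$ ranges over configurations. Reversibility gives
$$\|\pi_{\mathcal A}P^t-\pi_{\mathcal A}\|_{\rm TV}\le t\,Q(\mathcal A,\mathcal A^c)/\pi(\mathcal A).\tag{2.1}$$

**Lemma 2.1** (Spectral gap bounds). *Let $\mathrm{gap}$ be the spectral gap of $P$.*

*(i) $t_{\rm mix}\le\lceil\mathrm{gap}^{-1}\log(4/\min\pi)\rceil$.*

*(ii) Some non-trivial increasing set $\mathcal I$ satisfies $Q(\mathcal I,\mathcal I^c)\le\sqrt{2\,\mathrm{gap}}\,\min(\pi(\mathcal I),\pi(\mathcal I^c))$.*

*(iii) Suppose that the vertices can be ordered so that at most $w$ edges leave each initial segment. Then $\mathrm{gap}^{-1}\le2n^2e^{4\beta w}$, whatever the fields.*

*Proof.* Part (i) is standard [LP, Chapter 12], since $P$ has non-negative spectrum. For (ii), the second eigenvalue has an increasing eigenfunction [N], and the proof of Cheeger's inequality provides a level set of this function with the stated conductance.

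Part (iii) is the canonical path bound of [BKMP]. Join $\sigma$ to $\tau$ by changing spins in the given order. If $\eta$ lies on this path and $\eta'$ is the complementary mixture of $\sigma$ and $\tau$, then $\pi(\sigma)\pi(\tau)\le e^{4\beta w}\pi(\eta)\pi(\eta')$, because the fields cancel. Thus a transition $(\eta,\zeta)$ carries load at most $e^{4\beta w}\min(\pi(\eta),\pi(\zeta))$. This is at most $2ne^{4\beta w}\pi(\eta)P(\eta,\zeta)$, and paths have length at most $n$. ∎

### 2.2. Small sets in the configuration model

**Lemma 2.2** (Random graphs satisfy the assumptions). *Assume (D1), with integrable i.i.d. fields. There are sets $\mathcal G_n$ of marked graphs, of probability $1-o(1)$, such that every sequence $G_n\in\mathcal G_n$ satisfies (A1)–(A3), with the limit tree of Section 1.2.2.*

*Proof.* Assumptions (A1) and (A2) hold in probability, by local convergence, (D1) and the law of large numbers. By a diagonal argument, it suffices to prove (A3) whp for each fixed $\gamma$.

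A fixed set of total degree $j\le\ell_n/2$ spans at least $m$ edges with probability at most
$$\frac{(j^2/2)^m}{m!}\Big(\frac2{\ell_n}\Big)^m\le\Big(\frac{ej^2}{m\ell_n}\Big)^m .$$
If the set has $k$ vertices, $m>k+\gamma j$ and $ej\le\gamma\ell_n$, this is at most $(ej/(\gamma\ell_n))^{k+\gamma j}$. Summing over sets of total degree $j$ gives at most
$$\sum_k\frac{n^k}{k!}\Big(\frac{ej}{\gamma\ell_n}\Big)^{k+\gamma j}\le\big(C_\gamma(j/n)^\gamma\big)^j .$$
For small $\alpha'$, the sum over $1\le j\le\alpha'n$ tends to zero. By uniform integrability, sets of at most $\alpha n$ vertices have total degree at most $\alpha'n$ once $\alpha$ is small. ∎

## 3. The Galton–Watson tree: Proof of Proposition 1.1

Write $|x|$ for the generation of $x\in\mathsf T$. Given inputs $z_x\in[-\beta,\beta]$ for $|x|=\ell$, let $\Phi_\ell(z)$ be the root message obtained by running (1.1) from these inputs. Then $\Phi_\ell$ is increasing, and $u^\pm=\lim_\ell\Phi_\ell(\pm\beta)$. We have
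$$\xi'(h)=\frac{\sinh2\beta}{\cosh2\beta+\cosh2h}\in(0,\theta],\qquad|(\log\xi')'|\le2 .$$
Consequently $\partial_x\Phi_\ell=\prod_{v\prec x}\xi'(h_v)\le\theta^\ell$.

Changing $z_x$ changes $h$ at the $j$th ancestor of $x$ by at most $2\beta\theta^{j-1}$. Therefore, with $C_0=e^{4\beta/(1-\theta)}$,
$$\partial_x\Phi_\ell(z)\le C_0\exp\Big(2\ell\sum_{y\ne x}|z_y-z'_y|\Big)\,\partial_x\Phi_\ell(z').\tag{3.1}$$
For a solution $u$, put $\chi_\ell=\mathbb E\sum_{|x|=\ell}\partial_x\Phi_\ell(u)$, so that $\chi(u)=\sum_{\ell\ge0}\chi_\ell$.

Given the first $\ell$ generations, the supremum of $\partial_x\Phi_\ell(u)$ over the input at $x$ is independent of $\mathsf T_x$. Hence (3.1) gives, for every $\varphi\ge0$,
$$\mathbb E\sum_{|x|=\ell}\partial_x\Phi_\ell(u)\,\varphi(\mathsf T_x)\ge C_0^{-1}\chi_\ell\,\mathbb E\varphi(\mathsf T).\tag{3.2}$$

### 3.1. Consequences of stability

An *envelope* of a solution $u$ is a measurable interval $I=I(\mathsf T)\subset[-\beta,\beta]$ containing $u(\mathsf T)$. Write $I_y=I(\mathsf T_y)$. For $|x|=\ell$, define
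$$W^I(x)=\sup\{\partial_x\Phi_\ell(z):z_x\in[-\beta,\beta],\ z_y\in I_y\text{ for }y\ne x\}.$$
Given the first $\ell$ generations, $W^I(x)$ is independent of $\mathsf T_x$.

**Lemma 3.1** (Contraction near a stable solution). *If $u$ is stable, there are $\ell\ge1$ and $\delta>0$ such that $\mathbb E\sum_{|x|=\ell}W^I(x)\le1/2$ for every envelope with $\mathbb E|I|\le\delta$.*

*Proof.* Choose $\ell$ with $C_0\chi_\ell\le1/4$. As $\delta\to0$, we have $\sum_{|y|=j}|I_y|\to0$ in probability for each $j\le\ell$, uniformly over envelopes.

We first bound the contribution of those $x$ that have an ancestor with more than $M$ children. If $\nu<\infty$, it is at most $\ell\nu^{\ell-1}\mathbb E[K;K>M]$.

Suppose instead that $\nu=\infty$, so that $\mathbb E u\ne0$. Consider an ancestor $v$ of $x$ with $k$ children. For all admissible inputs, the $k-1$ children off the path send messages that lie in i.i.d. intervals. These intervals contain copies of $u$, and have mean length at most $|\mathbb E u|/2$ when $\delta$ is small. By Hoeffding's inequality, outside an event of probability $Ce^{-ck}+\mathbb P(|b_v|>ck)$, we have $|h_v|\ge ck-C$ whatever the message along the path. Thus $\xi'(h_v)$ is bounded by a variable of conditional mean at most $C/k$. This variable depends only on $b_v$ and the off-path subtrees at $v$, so the variables for different ancestors are conditionally independent. The contribution is then at most $\ell C^\ell\,\mathbb P(K>M)$.

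In either case, fix $M$ so that the contribution is at most $1/8$. At most $M^\ell$ vertices $x$ remain, and each has $W^I(x)\le1$. By (3.1), they contribute at most $C_0\chi_\ell+o(1)$ as $\delta\to0$. ∎

Define the worst-case influences
$$W_j(x)=\sup_z\partial_x\Phi_j(z),\qquad Z_j=\sum_{|x|=j}W_j(x).\tag{3.3}$$
On $\mathsf T$, let $d_v$ be one plus the number of children of $v$. Let $u^-_\varepsilon$ be the smallest solution for the fields $b_v+\varepsilon d_v$, and $u^+_{-\varepsilon}$ the largest for the fields $b_v-\varepsilon d_v$.

**Lemma 3.2** (Continuity and decay of influences).

*(i) If $u^-$ is stable, then $u^-_\varepsilon\to u^-$ in $L^1$ as $\varepsilon\downarrow0$. If $u^+$ is stable, then $u^+_{-\varepsilon}\to u^+$ in $L^1$.*

*(ii) If $\nu<\infty$ and $u^+=u^-$ is stable, then $\liminf_j\mathbb E Z_j=0$.*

*Proof.* Take $\ell$ and $\delta$ from Lemma 3.1.

(i) By symmetry it suffices to treat $u^-$. Let $\Phi^\varepsilon_\ell$ be the recursion for the fields $b_v+\varepsilon d_v$. Then
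$$0\le\Phi^\varepsilon_\ell-\Phi_\ell\le\min\Big(2\beta,\ \varepsilon\sum_{|v|<\ell}d_v\Big),$$
and the mean $\kappa(\varepsilon)$ of the right side tends to zero.

Set $U^0=u^-$ and $U^{j+1}=\Phi^\varepsilon_\ell((U^j(\mathsf T_x))_{|x|=\ell})$, so that $U^j\ge u^-$. Put $\delta_j=\mathbb E(U^j-u^-)$. Change the inputs one at a time and use the envelope $[u^-,U^j]$. By the independence of $W^I(x)$ and $\mathsf T_x$, we get $\delta_{j+1}\le\delta_j/2+\kappa(\varepsilon)$ whenever $\delta_j\le\delta$. For small $\varepsilon$, induction gives $\delta_j\le2\kappa(\varepsilon)$ for all $j$. Since $u^-\le u^-_\varepsilon\le\liminf_jU^j$, Fatou's lemma proves the claim.

(ii) By uniqueness, $I=[\Phi_k(-\beta),\Phi_k(\beta)]$ has $\mathbb E|I|\le\delta$ for some $k$. For $j\ge k$, any inputs in generation $\ell+j$ produce messages in $I_x$ at the vertices $x$ of generation $\ell$. The chain rule gives $Z_{\ell+j}\le\sum_{|x|=\ell}W^I(x)Z_j(\mathsf T_x)$. Hence $\mathbb E Z_{\ell+j}\le\mathbb E Z_j/2$, and $\mathbb E Z_k\le\nu^k<\infty$. ∎

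### 3.2. Verifying stability

**Lemma 3.3** (Stable solutions).

*(i) Both $u^-$ and $u^+$ are stable for almost every $B$.*

*(ii) Let $b_v\equiv B\ge0$. A solution $u\ge0$ with $\mathbb E u>0$ is stable and equals $u^+$.*

*Proof.* (i) Let $u(B)$ be either extremal solution. The function $B\mapsto\mathbb E u(B)$ is strictly increasing. So it vanishes at most once and has a finite derivative almost everywhere.

For $\eta>0$, $u(B+\eta)$ is at least the output of the depth-$\ell$ recursion with field $B+\eta$ and inputs $u(B)$. By Fatou's lemma and (3.2), the derivative is at least
$$\sum_{j<\ell}\mathbb E\sum_{|x|=j}\partial_x\Phi_j(u)\,\xi'(h_x)\ge C_0^{-1}\,\mathbb E\xi'(h)\sum_{j<\ell}\chi_j .$$
Letting $\ell\to\infty$ shows that $\chi(u)<\infty$ wherever the derivative is finite.

(ii) Put $M_\ell=\sum_{|x|=\ell}\partial_x\Phi_\ell(u)\,u_x\ge0$. The chain rule gives
$$M_{\ell+1}=\sum_{|x|=\ell}\partial_x\Phi_\ell(u)\,\xi'(h_x)(h_x-B).$$
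Let $\varphi=\xi(h)-h\xi'(h)$. Since $\xi$ is strictly concave on $[0,\infty)$, we have $\varphi\ge0$ and $\mathbb E\varphi>0$. By (3.2), $\mathbb E(M_\ell-M_{\ell+1})\ge C_0^{-1}\chi_\ell\,\mathbb E\varphi$. Summing over $\ell$ proves stability.

Finally, $\Phi_\ell$ is concave on non-negative inputs. Therefore $\mathbb E(u^+-u)\le\beta\chi_\ell\to0$. ∎

*Proof of Proposition 1.1.* By symmetry take $B\ge0$, so that $u^+\ge0$. For $B>0$, Lemma 3.3(ii) shows that uniqueness holds if and only if $u^-(B)\ge0$ a.s. This property is monotone in $B$. Thus
$$B_c^{GW}=\inf\{B>0:u^-(B)\ge0\text{ a.s.}\}\tag{3.4}$$
separates uniqueness from non-uniqueness as claimed.

Suppose that $\nu\theta\le1$ and $B=0$. Then $\mathbb E u^+=\mathbb E\xi(h)\le\nu\theta\,\mathbb E u^+$, with strict inequality unless $h=0$ a.s. Hence $u^\pm(0)=0$ and $B_c^{GW}=0$.

Suppose that $\nu\theta>1$. A tree has a zero-field phase transition when $\theta$ times its branching number exceeds one [Ly1]. The branching number of $\mathsf T$ equals $\nu$ on survival [Ly2]. So $\mathbb E u^+(0)>0$, and $u^-(0)=-u^+(0)$ is stable by Lemma 3.3(ii). Since $d_v\ge1$, Lemma 3.2(i) gives $\mathbb E u^-(B)<0$ for small $B>0$. Hence $B_c^{GW}>0$.

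It remains to prove finiteness. For large $B$, we have $\mathbb E u^-\ge\mathbb E\xi(B-\beta K)\ge\beta/2$. Let $S_j$ be a sum of $j$ independent copies of $u^-$. Changing the children's messages one at a time gives
$$\mathbb E(u^+-u^-)\le\mathbb E(u^+-u^-)\sum_{k\ge1}\mathbb P(K=k)\,k\,\mathbb E\xi'\big((B-\beta+S_{k-1})_+\big).$$
By Hoeffding's inequality, the last expectation is at most $Ce^{-ck}$, uniformly in large $B$. For each $k$ it tends to zero as $B\to\infty$. So the sum is less than one for large $B$, and uniqueness holds. ∎

## 4. Slow mixing: Proof of Theorem 1.4(i)

Assume (A1)–(A3) and fix $\varepsilon>0$. A *test function* is an isomorphism-invariant function $f_v(\sigma)\in[0,1]$ of a ball of fixed radius around $v$, continuous in the fields and increasing in the spins. The main step is the following.

**Proposition 4.1** (The minus phase traps the dynamics). *There is $c>0$ such that, for every test function $f$ and all times $t_n\le e^{cn}$,*
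$$\limsup_n\frac1n\sum_v\mathbb E f_v(X^-_{t_n})\le\mathbb E\,\mu^-_\varepsilon(f_o).$$

### 4.1. Local limits of spin configurations

A *limit law* is a subsequential local weak limit $(T,o,b,\sigma)$ of the graphs $G_n$, marked by their fields and by arbitrary deterministic spin configurations. Every limit law satisfies the mass transport principle [AL].

Fix a limit law. A *vertex set* will always mean a set $S=\{v:(T,v,b,\sigma)\in\mathcal S\}$ of non-isolated vertices, with $\mathcal S$ Borel. Functions on edges are likewise measurable and independent of the choice of root. Let $\deg_S(v)$ be the number of neighbors of $v$ in $S$, and put
$$\rho(S)=\mathbb P(o\in S),\qquad\operatorname{vol}(S)=\mathbb E[d_o;o\in S],\qquad e(S)=\tfrac12\mathbb E[\deg_S(o);o\in S].$$
Note that $\rho\le\operatorname{vol}$.

Let $S^{(k)}$ be the $k$-neighborhood of $S$. Mass transport gives $\rho(S^{(k)})\le\mathbb P(|\Lambda(o,2k)|>M)+M\rho(S)$ for all $M$. Since $\mathbb E d_o<\infty$, it follows that
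$$\operatorname{vol}(S^{(k)})\le\omega_k(\rho(S)).\tag{4.1}$$
Here $\omega_k$ is non-decreasing, depends only on the law of $(T,o)$, and satisfies $\omega_k(x)\to\omega_k(0)=0$ as $x\downarrow0$. In particular, $\rho(S)=0$ implies that $S$ is a.s. empty.

Assumption (A3) passes to the limit in the form
$$\rho(S)<\alpha(\gamma)\quad\Longrightarrow\quad e(S)\le\rho(S)+\gamma\operatorname{vol}(S).\tag{4.2}$$
To see this, take a compact $\mathcal K\subset\mathcal S$ and a small open neighborhood $\mathcal O$ of $\mathcal K$. Apply (A3) to the vertices of $G_n$ whose rooted marked graph lies in $\mathcal O$. By the portmanteau theorem, their edge density is asymptotically at least that of $\mathcal K$. By the same theorem and (A2), their density and volume are asymptotically at most those of $\overline{\mathcal O}$. Now shrink $\mathcal O$ to $\mathcal K$, and then let $\mathcal K$ exhaust $\mathcal S$ in measure.

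### 4.2. Erosion of a small excess

Set $J=\lceil2\beta/\varepsilon\rceil$, $\gamma=1/(12J(2J+1))$ and $\alpha=\alpha(\gamma)$.

**Lemma 4.2** (A small excess stays near its source). *Let $A$ be a vertex set. Let $\Delta$ be a function on directed edges, with values in $[0,2\beta]$, such that*
$$\Delta_{v\to w}\le\Big(\sum_{x\sim v,\,x\ne w}\Delta_{x\to v}-\varepsilon d_v\Big)_+\qquad\text{whenever }v\notin A.\tag{4.3}$$
*Let $U=A\cup\{v:\Delta_{v\to w}>0\text{ for some }w\}$. If $\rho(U)<\alpha$, then $\operatorname{vol}(U)\le\omega_J(50J\operatorname{vol}(A))$.*

*Proof.* Call a directed edge *active* if $\Delta$ is positive on it. The *predecessors* of $v\to w$ are the edges $x\to v$ with $x\ne w$. An *anchor* is a self-avoiding path in $U$ that is infinite or ends in $A$.

By (4.3), an active edge with tail outside $A$ has an active predecessor. Tracing predecessors from an active edge $v\to w$ therefore produces an anchor from $v$ that avoids $w$.

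Let $H$ consist of $A$ and of all vertices from which two anchors start along different edges. Extending anchors by one edge gives two facts:

1. Each $v\in H\setminus A$ has at least two neighbors in $H$, namely the next vertices on its two anchors.
2. If $v\in H$ and $x\to v$ is active, then $x\in H$.

Trace back from an active edge for as long as the tail is outside $A$ and the active predecessor is unique. Each step increases $\Delta$ by at least $\varepsilon$, so we stop after fewer than $J$ steps. The final edge either has its tail in $A$ or has two active predecessors. In both cases its tail lies in $H$. Thus
$$U\subset H^{(J)}.\tag{4.4}$$

Let $Y=A\cup\{v\in H:\deg_H(v)\ge3\}$, and let $q=\mathbb E[\deg_H(o);o\in Y]$. Given $v\in H\setminus Y$, apply the tracing to an active edge entering $v$. By fact 2, the traced path stays in $H$, and it therefore ends in $Y$. So $v$ is within distance $J$ of $Y$ in $H$.

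All vertices of $H\setminus Y$ have degree two in $H$. Mass transport along these chains gives $\rho(H\setminus Y)\le Jq$. Hence
$$2e(H)\le(2J+1)q,\qquad e(H)-\rho(H)=\tfrac12\mathbb E[\deg_H(o)-2;o\in Y]\ge\frac q6-\rho(A).$$

By (4.3), at least $d_v/J$ active edges enter each $v\in H\setminus A$. Fact 2 then gives $d_v\le J\deg_H(v)$, so
$$\operatorname{vol}(H)\le\operatorname{vol}(A)+J(2J+1)q .$$
Since $H\subset U$, we may apply (4.2) to $H$. This yields
$$\frac q6-\rho(A)\le\gamma\operatorname{vol}(A)+\frac q{12}.$$
Thus $q\le24\operatorname{vol}(A)$, and $\rho(H)\le\rho(A)+(J+1)q\le50J\operatorname{vol}(A)$. Now use (4.4) and (4.1). ∎

Given spins $\sigma$ on a tree, define messages by
$$u^0_{v\to w}=\beta\sigma_v,\qquad h^j_{v\to w}=b_v+\sum_{x\sim v,\,x\ne w}u^{j-1}_{x\to v},\qquad u^j_{v\to w}=\xi(h^j_{v\to w}).$$
Let $\bar h^j,\bar u^j$ be the corresponding messages for the fields $b_v+\varepsilon d_v$ and the spins $-\mathbf1$. They increase to limits $\bar h,\bar u$, which are the messages of $\mu^-_\varepsilon$.

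**Lemma 4.3** (Erosion). *There is $a>0$ such that the following holds for every limit law and every $r\ge1$. If*
$$A=\{v:h^r_{v\to w}(\sigma)>\bar h_{v\to w}\text{ for some }w\}$$
*satisfies $\rho(A)\le a$, then a.s. $\limsup_ju^j_{v\to w}(\sigma)\le\bar u_{v\to w}$ on every directed edge.*

*Proof.* Put $y=\omega_J(50J\omega_0(a))$. Choose $a$ so small that $a$, $y$ and $\omega_1(y)$ are all less than $\alpha$.

Let $\Delta^j=(u^j-\bar u)_+$. Since $\xi$ is increasing and 1-Lipschitz,
$$\Delta^{j+1}_{v\to w}\le\Big(\sum_{x\sim v,\,x\ne w}\Delta^j_{x\to v}-\varepsilon d_v\Big)_+.\tag{4.5}$$
For $k\ge r$, the function $\max_{r\le j\le k}\Delta^j$ therefore satisfies (4.3) with source $A$. Let $U_k$ be the corresponding set in Lemma 4.2. Then $U_r=A$ and $U_k\subset U_{k+1}\subset U_k^{(1)}$.

If $\rho(U_k)<\alpha$, Lemma 4.2 improves this to $\rho(U_k)\le y$. In turn, (4.1) gives $\rho(U_{k+1})\le\omega_1(y)<\alpha$. By induction, $\rho(\bigcup_kU_k)\le y<\alpha$.

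By (4.5), $\limsup_j\Delta^j$ satisfies (4.3) with an *empty* source. The tails of its active edges lie in $\bigcup_kU_k$. A final application of Lemma 4.2 shows that it vanishes. ∎

### 4.3. Construction of the bottleneck: Proof of Proposition 4.1

Let $\phi(y)=\min(1,(1+2y/\varepsilon)_+)$. Define the test function
$$f^r_v(\sigma)=\phi\Big(\max_{w\sim v}\big(h^r_{v\to w}(\sigma)-\bar h^r_{v\to w}\big)\Big),$$
with $f^r_v=0$ if $v$ is isolated or $\Lambda(v,r)$ is not a tree. Then $f^r_v(-\mathbf1)=0$, and $f^r_v=1$ on the set $A$ of Lemma 4.3.

We claim that $\mathbb E\mu^-_\varepsilon(f^r_o)\to0$ as $r\to\infty$. Fix the marked tree. Let $\tanh H_r(\sigma)$ be the root magnetization for the fields $b+\varepsilon d$, given the spins $\sigma$ at distance $r$. Under $\mu^-_\varepsilon$, its mean is $\mu^-_\varepsilon(\sigma_o)$. Its minimum is $\tanh H_r(-\mathbf1)$, which tends to the same value. Since $H_r$ is bounded uniformly in $r$, it follows that $H_r(\sigma)-H_r(-\mathbf1)\to0$ in $\mu^-_\varepsilon$-probability. Monotonicity of the incoming messages gives
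$$h^r_{o\to w}(\sigma)-\bar h^r_{o\to w}\le H_r(\sigma)-H_r(-\mathbf1)-\varepsilon .$$
This proves the claim.

Fix $r$ with $\mathbb E\mu^-_\varepsilon(f^r_o)\le a/4$. On $G_n$, define for $s\ge0$
$$F(\sigma)=\sum_vf^r_v(\sigma),\qquad\pi_{n,s}(\sigma)\propto\pi(\sigma)\,e^{sF(\sigma)}\,\mathbf 1_{\{F(\sigma)\le an\}}.$$

**Lemma 4.4** (The constrained measure lies below the minus phase). *For every test function $f$ and every non-negative sequence $s_n\to0$,*
$$\limsup_n\frac1n\sum_v\pi_{n,s_n}(f_v)\le\mathbb E\mu^-_\varepsilon(f_o).$$

*Proof.* Let $f$ have radius $k$, and let $R>k$. Let $\Pi_Rf_v(\sigma)$ be the mean of $f_v$ under the Ising measure on $\Lambda(v,R-1)$ with fields $b$ and boundary condition $\sigma$. This is again a test function.

Changing the spins in this ball changes $F$ by at most $|\Lambda(v,R+r)|$. The event $\{F\le an\}$ is decreasing. So the FKG inequality gives
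$$\pi_{n,s}\big(f_v\,\big|\,\sigma\text{ outside }\Lambda(v,R-1)\big)\le\min\big(1,\ e^{s|\Lambda(v,R+r)|}\,\Pi_Rf_v(\sigma)\big).$$
Ball sizes are tight and $s_n\to0$. Therefore, for each fixed $R$,
$$\frac1n\sum_v\pi_{n,s_n}(f_v)\le\frac1n\sum_v\pi_{n,s_n}(\Pi_Rf_v)+o(1).\tag{4.6}$$

Sample $\sigma_n$ from $\pi_{n,s_n}$, and consider the empirical law of $(G_n,v,b,\sigma_n)$ over $v$. These random laws lie in a fixed compact set, by (A1) and the finiteness of the spin space. Pass to a subsequence that attains the limsup in the lemma and along which they converge in distribution to a random law $\mathbf Q$.

By Skorokhod's representation theorem, $\mathbf Q$ is a.s. a limit law with $\mathbf Q(f^r_o)\le a$. Lemma 4.3 therefore applies to it.

On a tree, the marginal on $\Lambda(o,k)$ of the measure defining $\Pi_Rf_o$ is an Ising measure. Its fields are $b$ plus the messages $u^{R-k-1}$ entering the ball. The corresponding marginal of $\mu^-_\varepsilon$ has fields $b+\varepsilon d$ plus the messages $\bar u$. Lemma 4.3 thus gives
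$$\limsup_R\Pi_Rf_o\le\mu^-_\varepsilon(f_o)\qquad\mathbf Q\text{-a.s.}$$
The right side of (4.6) converges to $\mathbb E\,\mathbf Q(\Pi_Rf_o)$. Let $R\to\infty$ and use the reverse Fatou lemma. ∎

*Proof of Proposition 4.1.* There is a fixed $s>0$ such that $\pi_{n,s}(F)\le an/2$ for all large $n$. Otherwise we could find $n_j\uparrow\infty$ with $\pi_{n_j,1/j}(F)>an_j/2$, contradicting Lemma 4.4 for $f=f^r$.

By convexity, $\log\pi_{n,0}(e^{sF})\le s\,\pi_{n,s}(F)\le san/2$. Markov's inequality gives
$$\pi_{n,0}(F\ge3an/4)\le e^{-san/4}.\tag{4.7}$$

One spin flip changes $F$ by at most $\max_v|\Lambda(v,r)|$, which is $o(n)$. Indeed, a ball of linear size would give linearly many balls of radius $2r$ with linear size, contradicting (A1). So the chain can leave $\{F\le an\}$ only from the event in (4.7). By (2.1),
$$\|\pi_{n,0}P^t-\pi_{n,0}\|_{\rm TV}\le te^{-san/4}.$$
The law of $X^-_t$ is dominated by $\pi_{n,0}P^t$. Taking $c=sa/8$ and applying Lemma 4.4 with $s_n=0$ proves the proposition. ∎

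### 4.4. Separating the two phases

*Proof of Theorem 1.4(i).* Take $\varepsilon$ as in the definition of robust coexistence. For an increasing event $I$, put $\psi_I=\mu^+_{-\varepsilon}(I)-\mu^-_\varepsilon(I)$. For some $k$, with positive probability, there is an increasing $I\subset\{-1,1\}^{\Lambda(o,k)}$ with $\psi_I>0$.

Let $\psi^R_I$ be the approximation of $\psi_I$ that uses plus and minus boundary conditions, respectively, at distance $R$. Let $f_o$ be the average of $(\psi^R_I)_+\mathbf 1_I$ over all increasing events $I$ on $\Lambda(o,k)$. This is a test function. As $R\to\infty$,
$$\mathbb E\big[\mu^+_{-\varepsilon}(f_o)-\mu^-_\varepsilon(f_o)\big]\longrightarrow\mathbb E\operatorname{avg}_I\,(\psi_I)_+^2>0 .$$
Fix $R$ for which the left side is positive.

Apply Proposition 4.1 to $X^-$, and its spin-flipped version to $X^+$. For some $c,c_0>0$ and all large $n$, the laws of the two chains at time $\lfloor e^{cn}\rfloor$ are at total variation distance at least $c_0$. This distance is at most $2^{-j}$ at time $jt_{\rm mix}$. Hence $\liminf n^{-1}\log t_{\rm mix}\ge c$. ∎

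## 5. Subexponential mixing: Proof of Theorem 1.4(ii)

Suppose that robust coexistence fails, but that $t_{\rm mix}\ge e^{4cn}$ along a subsequence for some $c>0$. By (A2), $\log(1/\min\pi)=O(n)$. Lemma 2.1(i)–(ii) then gives increasing sets $\mathcal I$ with
$$Q(\mathcal I,\mathcal I^c)\le e^{-cn}\min(\pi(\mathcal I),\pi(\mathcal I^c)).\tag{5.1}$$

**Step 1: The bottleneck is thick and survives small fields.** Let $\mathcal I'$ be the set of configurations within Hamming distance $\eta n$ of $\mathcal I$. It is increasing. Every $\sigma\in\mathcal I'\setminus\mathcal I$ is within distance $\eta n$ of both ends of some transition between $\mathcal I$ and $\mathcal I^c$.

By (A2), changing at most $\eta n$ spins changes $\pi$ by a factor at most $e^{\kappa n}$, where $\kappa=\kappa(\eta)\to0$ as $\eta\to0$. After enlarging $\kappa$, the same bound holds for the size of a Hamming ball of radius $\eta n$. Thus, for small $\eta$ and large $n$,
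$$\pi(\mathcal I'\setminus\mathcal I)\le2ne^{2\kappa n}Q(\mathcal I,\mathcal I^c)\le e^{-3cn/4}\pi(\mathcal I^c).\tag{5.2}$$
Adding the fields $\pm\varepsilon d_v$ changes $\pi$ and $Q$ by factors $e^{O(\varepsilon n)}$. Fix $\varepsilon>0$ so small that (5.1) and the outer inequality of (5.2) hold for both perturbed models, with the factor $e^{-cn/2}$.

Work in continuous time with common updates. Let $Y^-$ start from $-\mathbf1$ and use the fields $b+\varepsilon d$. Let $Y^+$ start from $+\mathbf1$ and use the fields $b-\varepsilon d$. By monotonicity and (2.1), for every fixed $t$ we have $Y^-_t\notin\mathcal I'$ and $Y^+_t\in\mathcal I$ whp. On this event, the pointwise maximum of $Y^-_t$ and $Y^+_t$ lies in $\mathcal I$. Therefore, along the subsequence,
$$\liminf_n\frac1n\sum_v\mathbb P\big(Y^+_t(v)>Y^-_t(v)\big)\ge\eta\qquad\text{for every }t.\tag{5.3}$$

**Step 2: The two chains cross locally.** Let $Y^{\pm,k}$ be the same chains with all spins outside $\Lambda(v,k-1)$ frozen at their initial values. Then $Y^{-,k}\le Y^-$ and $Y^{+,k}\ge Y^+$. By (A1) and (5.3), on the limiting tree,
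$$\mathbb P\big(Y^{+,k}_t(o)>Y^{-,k}_t(o)\big)\ge\eta\qquad\text{for all }k,t.\tag{5.4}$$

For almost every marked tree, $\mu^+_{-\varepsilon}\preceq\mu^-_\varepsilon$. So we can sample $\zeta^+\le\zeta^-$ with these respective laws. Evolve them inside $\Lambda(o,k-1)$, using their respective fields and the common updates. Both remain stationary, and
$$\zeta^+_t\le\zeta^-_t,\qquad\zeta^+_t\le Y^{+,k}_t,\qquad Y^{-,k}_t\le\zeta^-_t .$$
The event in (5.4) forces one of the last two inequalities to be strict at $o$. Given the tree, its probability is therefore at most
$$\tfrac12\big(\mathbb E Y^{+,k}_t(o)-\mu^+_{-\varepsilon}(\sigma_o)\big)+\tfrac12\big(\mu^-_\varepsilon(\sigma_o)-\mathbb E Y^{-,k}_t(o)\big).$$
This tends to zero as $t\to\infty$ and then $k\to\infty$. Bounded convergence contradicts (5.4). ∎

## 6. Rapid mixing in the stable uniqueness regime

**Proposition 6.1** (Rapid mixing). *Assume (D1) and (D2), and that $|g_v|$ has an exponential moment. If $u^+=u^-$ and this solution is stable, then (1.2) holds whp.*

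*Proof.* **Step 1: Exponential tails for the total influence.** By Lemma 3.2(ii), choose $L$ with $\mathbb E Z_L\le1/8$ and $\theta^L\le1/2$. Let $\mathbb E_n$ refer to the Galton–Watson tree defined from $D_n$ in place of $D$.

By (D1) and (D2), $\mathbb E_nZ_L\to\mathbb E Z_L$. Also, $Z_L$ is at most the size of generation $L$, which has a uniformly bounded exponential moment. Hence there is $s_0>0$ such that $\mathbb E_ne^{sZ_L}\le e^{s/2}$ for $0\le s\le s_0$ and large $n$.

The chain rule gives
$$Z_{(k+1)L}\le\sum_{|x|=L}W_L(x)Z_{kL}(\mathsf T_x).$$
The weights $W_L(x)$ are at most $1/2$, and are independent of the subtrees $\mathsf T_x$ given the first $L$ generations. Induction on $k$ yields $\mathbb E_ne^{sZ_{kL}}\le e^{s2^{-k}}$ for $0\le s\le s_02^{k-1}$. Therefore
$$\mathbb P_n\big(Z_{kL}>2^{-k}(\log n)^2\big)\le\exp\big(\tfrac{s_0}2(1-(\log n)^2)\big).\tag{6.1}$$

**Step 2: Geometry of balls.** Let $d_*=\max(2,\max_vd_v)=O(\log n)$. Define $R_1=1+k_1L$ and $R_2=R_1+1+k_2L$, where $k_1$ and $k_2$ are the least integers with
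$$\beta d_*\,2^{-k_1}(\log n)^2\le\tfrac14,\qquad\beta d_*^{R_1+1}\,2^{-k_2}(\log n)^2\le\tfrac14.\tag{6.2}$$
Then $R_2=O(\log d_*\cdot\log\log n)$. A ball of radius $R_2$ has at most $N=d_*^{R_2+2}=n^{o(1)}$ vertices and half-edges. We claim that the following hold whp.

- **(G1)** Every ball of radius $R_2$ contains at most one cycle, and $\max_v|b_v|=O(\log n)$.
- **(G2)** Take any half-edge at any vertex $x$, and explore from $x$ through its other half-edges for $kL$ generations, where $1\le k\le k_2$. If no vertex is met twice, the resulting tree has $Z_{kL}\le2^{-k}(\log n)^2$.
- **(G3)** Every path with at most $R_2$ vertices has total degree at most $w_n$. Here $w_n=O(\log n)$ in general, $w_n=4\log n/\log\log n$ for $G(n,\lambda/n)$, and $w_n=O(\log\log n)$ for bounded degrees.

For (G1), the exploration of a given ball closes two cycles with probability $O(N^4/n^2)$. The bound on the fields follows from their exponential moment.

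For (G2), start from a uniform half-edge. Each tree then has probability at most $(1-2N/\ell_n)^{-N}\le2$ times its Galton–Watson probability. Now apply (6.1) and a union bound.

For (G3), the case of bounded degrees is immediate. Otherwise, for any $s>0$, the failure probability is at most
$$e^{-sw_n}\,\ell_n\sum_{j\le R_2}\Big(\frac2{\ell_n}\sum_vd_v^2e^{sd_v}\Big)^j .$$
In general, take $s=a_0/2$, so that the bracket is bounded. For $G(n,\lambda/n)$, take $s=\frac12\log\log n$, so that the bracket is $e^{O(\sqrt{\log n})}$ whp by Markov's inequality. In both cases the sum is $n^{o(1)}$, and $w_n=2s^{-1}\log n$ suffices.

**Step 3: Spatial mixing at every vertex.** Assume (G1)–(G3) and fix $v$. If $\Lambda(v,R_1)$ is a tree, put $(r,R,k)=(1,R_1,k_1)$. Otherwise put $(r,R,k)=(R_1+1,R_2,k_2)$. By (G1), $\Lambda(v,R)\setminus\Lambda(v,r-1)$ consists of at most $d_*^r$ disjoint trees of depth at most $kL$. Each is attached to $\Lambda(v,r-1)$ by a single edge.

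For $y$ at distance $R$ from $v$, let $a_y$ be the largest change in the conditional probability of $\{\sigma_v=1\}$ caused by flipping the boundary spin $y$, over all values of the other boundary spins. This flip changes the message from the tree containing $y$ by at most $2\beta W_{kL}(y)$. Changing a single field by $\delta$ changes the probability of $\{\sigma_v=1\}$ by at most $\delta/2$. By (G2) and (6.2),
$$\sum_ya_y\le\beta d_*^r\,2^{-k}(\log n)^2\le\tfrac14.\tag{6.3}$$

**Step 4: Local mixing and censoring.** Order $\Lambda(v,R-1)$ by depth-first search of a breadth-first spanning tree. By (G1) and (G3), at most $w_n+1$ of its edges leave any initial segment. Apply Lemma 2.1(iii), absorbing the boundary spins into the fields. It shows that, under any boundary condition, the continuous-time dynamics in this ball is within $1/(8N)$ of equilibrium at a time
$$\tau=O(N^2e^{4\beta w_n}\log n).$$

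We finish as in [MS]. Put $p(t)=\max_v\mathbb P(X^+_t(v)\ne X^-_t(v))$. During $(t,t+\tau]$, censor all updates outside $\Lambda(v,R-1)$. This can only increase the difference between the plus probabilities at $v$, which equals the disagreement probability.

If the chains agree on $\Lambda(v,R)$ at time $t$, the censored chains agree at $v$ at time $t+\tau$. Otherwise, the conditional difference is at most $1/(4N)$ plus the sum of $a_y$ over the disagreeing boundary vertices. By (6.3),
$$p(t+\tau)\le\frac{Np(t)}{4N}+\frac{p(t)}4=\frac{p(t)}2 .$$
So the chains coalesce with probability at least $7/8$ by time $t_1=\tau\lceil\log_2(8n)\rceil$.

The number of updates by time $t_1$ is independent of the discrete-time coupling, and is at most $2nt_1$ with probability at least $1/2$. Hence
$$t_{\rm mix}\le\lceil2nt_1\rceil=O\big(nN^2e^{4\beta w_n}(\log n)^2\big).$$
Finally, $N\le e^{O((\log\log n)^3)}$ in general, and $N$ is polylogarithmic for bounded degrees. Together with (G3), this gives (1.2). ∎

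## 7. The phase diagram: Proof of Theorems 1.2 and 1.3

By Lemma 2.2, Theorem 1.4 applies to every sequence $G_n\in\mathcal G_n$. Choosing the graphs in $\mathcal G_n$ with extreme mixing times shows that its conclusions hold whp, with deterministic constants. The upper bounds $e^{Cn}$ follow from Lemma 2.1(i) and (iii) with $w=\ell_n/2$. Below, $m^-_\varepsilon$ and $m^+_{-\varepsilon}$ denote the root magnetizations of $\mu^-_\varepsilon$ and $\mu^+_{-\varepsilon}$.

*Proof of Theorem 1.3.* Stability for almost every $B$ is Lemma 3.3(i).

Suppose that uniqueness fails. Then $\mathbb E m^-<\mathbb E m^+$. Lemma 3.2(i) gives $\mathbb E m^-_\varepsilon<\mathbb E m^+_{-\varepsilon}$ for small $\varepsilon$. So robust coexistence holds, and Theorem 1.4(i) applies.

If uniqueness holds, then $\mu^+_{-\varepsilon}\preceq\mu^+=\mu^-\preceq\mu^-_\varepsilon$ for every $\varepsilon$. Theorem 1.4(ii) and Proposition 6.1 give part (ii). ∎

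*Proof of Theorem 1.2.* By symmetry, take $B\ge0$.

(i) By Lemma 3.3(i), choose $B'\in(B,B_c^{GW})$ at which $u^-$ is stable. By (3.4), $\mathbb P(u^-(B')<0)>0$. So for some $k$ with $\mathbb P(K=k)>0$, the sum of $B'$ and $k$ independent copies of $u^-(B')$ is negative with positive probability. Since $\mathbb P(D=k+1)>0$, and a further copy is negative with positive probability, we get $\mathbb P(m^-(B')<0)>0$.

By Lemma 3.2(i), $\mathbb P(m^-_\varepsilon(B')<0)>0$ for small $\varepsilon$. On this event, monotonicity in the field and spin-flip symmetry give
$$m^-_\varepsilon(B)\le m^-_\varepsilon(B')<0<-m^-_\varepsilon(B')=m^+_{-\varepsilon}(-B')\le m^+_{-\varepsilon}(B).$$
Thus robust coexistence holds at $B$, and Theorem 1.4(i) applies.

(ii) For every $\varepsilon>0$, uniqueness holds at $B+\varepsilon$. On a tree with at least one edge, all degrees are at least one. Therefore
$$\mu^+_{-\varepsilon}(B)\preceq\mu^+(B+\varepsilon)=\mu^-(B+\varepsilon)\preceq\mu^-_\varepsilon(B).$$
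On an isolated root, the two outer measures coincide. So robust coexistence fails, and Theorem 1.4(ii) applies.

(iii) Uniqueness holds by Proposition 1.1, and the solution is stable by Lemma 3.3(ii). Proposition 6.1 completes the proof. ∎
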